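\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{An implicit variational principle for the $N$-body problem and the uniqueness of the figure eight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In \cite{WWY1,WWY2}, Wang, Wang and Yan studied contact Hamiltonian systems through a variational principle whose Lagrangian contains the unknown. We give a similar principle for Newton's equations
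\[
\ddot x_i=\sum_{j\ne i}m_j\frac{x_j-x_i}{|x_j-x_i|^3},\qquad i=1,\dots,N,
\]
by placing the unknown mutual distances inside the Lagrangian. Two applications follow.
1. The action-minimizing figure eight of Chenciner and Montgomery is unique. It remains the only minimizer when its symmetry is relaxed to $D_3$ or to $\mathbf Z_6$, in any dimension. The minimizers of Marchal's problem $P_{12}$ are unique up to signs and form a continuous path from the eight to Lagrange's solution.
2. For all masses, we determine which three-body motions are eventually free time minimizers. In particular, a minimizing central configuration need not be minimal.
The proofs are not computer-assisted.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $m_1,\dots,m_N$ be positive masses, $N\ge3$. Let $E_d$ be the space of configurations $x\in(\R^d)^N$ with $\sum m_ix_i=0$, with the inner product $\langle x,y\rangle=\sum m_i\,x_i\cdot y_i$. Put $r_{ij}(x)=|x_i-x_j|$ and $r(x)=(r_{ij}(x))_{i<j}$. Newton's equations
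\begin{equation}\label{newton}
\ddot x=\nabla U(x),\qquad U(x)=\sum_{i<j}\frac{m_im_j}{r_{ij}(x)},
\end{equation}
are the Euler--Lagrange equations of the action $\A(x)=\int\big(\frac12|\dot x|^2+U(x)\big)dt$. Curves are of class $H^1$, and a \emph{solution} is a solution of \eqref{newton} without collisions.

We pursue three goals: \emph{1)} to obtain a criterion that identifies global minimizers of $\A$; \emph{2)} to settle the uniqueness problem for the minimizing figure eight and for the family $P_{12}$; \emph{3)} to decide which parabolic three-body motions are eventually free time minimizers.

Our criterion resembles a principle of Wang, Wang and Yan \cite{WWY1,WWY2}. For a contact Lagrangian $L(x,u,\dot x)$, they define an action function by the implicit relation
\[
h_{x_0,u_0}(x,t)=u_0+\inf_{\gamma(0)=x_0,\ \gamma(t)=x}\int_0^tL\big(\gamma(s),h_{x_0,u_0}(\gamma(s),s),\dot\gamma(s)\big)\,ds .
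\]
The unknown is frozen inside the Lagrangian, a classical problem is solved, and the answer is required to reproduce the unknown. We do the same with the mutual distances. For $\rho=(\rho_{ij})_{i<j}$ with positive entries, let
\[
U(x,\rho)=\sum_{i<j}m_im_j\Big(\frac{3}{2\rho_{ij}}-\frac{r_{ij}(x)^2}{2\rho_{ij}^3}\Big).
\]
If $\rho$ depends continuously on time, let $\A_\rho(x)=\int\big(\frac12|\dot x|^2+U(x,\rho)\big)dt$. This functional is quadratic in $x$.

\begin{proposition}[Implicit variational principle]\label{IVP}
Let $\Gamma$ be a set of curves in $E_d$ on a common compact interval. Suppose that $x\in\Gamma$ has no collisions and
\begin{equation}\label{fix}
\A_{r(x)}(x)=\inf_{y\in\Gamma}\A_{r(x)}(y).
\end{equation}
Then $x$ minimizes $\A$ on $\Gamma$. Every minimizer $y$ of $\A$ on $\Gamma$ has $r(y)=r(x)$ at all times and attains the infimum in \eqref{fix}.
\end{proposition}

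The proposition is elementary. The work lies in showing that \eqref{fix} can be solved, since the contraction argument of \cite{WWY2} is not available here.

Our first two theorems concern three unit masses. Fix $T>0$ and put $\tau=T/12$.

\begin{definition}[Choreographies]
A choreography is a $T$-periodic curve $q$ in $\R^d$ with $q(t)+q(t+T/3)+q(t+2T/3)=0$. It defines a curve $x^q$ in $E_d$ by $x^q_j(t)=q(t-jT/3)$, and its action is that of $x^q$ over one period.
\begin{itemize}
\item[(i)] $\Lambda^{\rm odd}_d$ is the set of choreographies with $q(-t)=-q(t)$.
\item[(ii)] $\Lambda^{\rm cyc}_d$ is the set of choreographies with $q(t+T/2)=\sigma q(t)$, where $\sigma$ changes the sign of the first coordinate.
\end{itemize}
\end{definition}

These are the symmetry classes $D_3$ and $\mathbf Z_6$, and their intersection is the class $D_6$. The figure eight was found numerically by Moore \cite{Moo}. Chenciner and Montgomery \cite{CM} constructed it by minimization, as an element of $\Lambda_2^{\rm odd}\cap\Lambda_2^{\rm cyc}$. Let $q_8$ be any loop given by their construction.

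\begin{theorem}\label{eight}
Let $d\ge2$.
\begin{itemize}
\item[(i)] The minimizers of the action on $\Lambda_d^{\rm odd}$ are exactly the images of $q_8$ under linear isometries $\R^2\to\R^d$.
\item[(ii)] The loop $q_8$ minimizes the action on $\Lambda^{\rm cyc}_d$. After a time shift, every minimizer on $\Lambda^{\rm cyc}_d$ is an isometric image of $q_8$.
\item[(iii)] Up to isometry, $q_8$ is the only $q\in\Lambda_2^{\rm odd}$ for which $x^q$ is a solution that is collinear only at the multiples of $T/6$.
\end{itemize}
\end{theorem}

Whether the minimizer is unique, and whether the two weaker symmetries give the same orbit, are questions that go back to \cite{CM} and to Chenciner's ICM lecture \cite{Ch02}; see also \cite{BFT}. The closest results known to us are the following two. Kapela and Zgliczy\'nski \cite{KZ} proved by computer that the numerically observed eight exists and is locally unique, which does not identify it with a minimizer. Montgomery \cite{Mon} proved uniqueness for the potential $1/r^2$, by a curvature argument special to that potential. We make no claim about loops without symmetry.

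\begin{definition}[The problem $P_{12}$]
Write $\R^3=\C\times\R$ and $x_j=(\eta_j,\xi_j)$. For $\theta\in[0,\pi/6]$, let $\Gamma_\theta$ be the space of curves $x=(\eta,\xi):[0,\tau]\to E_3$ such that
\begin{itemize}
\item[(i)] at time $0$, the half-turn $(\eta,\xi)\mapsto(\bar\eta,-\xi)$ fixes body $3$ and exchanges bodies $1$ and $2$;
\item[(ii)] at time $\tau$, the reflection $(\eta,\xi)\mapsto(e^{2i\theta}\bar\eta,\xi)$ fixes body $1$ and exchanges bodies $2$ and $3$.
\end{itemize}
\end{definition}

\begin{theorem}\label{P12}
For each $\theta\in[0,\pi/6]$ there is a solution $x^\theta=(\eta^\theta,\xi^\theta)$ such that the minimizers of $\A$ on $\Gamma_\theta$ are exactly $(\pm\eta^\theta,\pm\xi^\theta)$. The signs can be chosen so that $\theta\mapsto x^\theta$ is continuous in the uniform norm. The curve $x^0$ is a twelfth of the eight, lying in a vertical plane. The curve $x^{\pi/6}$ is a twelfth of Lagrange's circular solution, lying in the horizontal plane.
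\end{theorem}

Marchal \cite{Mar} introduced these minimizers, which continue to choreographies in rotating frames, and conjectured that they join Lagrange's solution to the eight. Uniqueness, continuity in $\theta$ and planarity at $\theta=0$ were left unproved \cite{Ch02}. Calleja, Garc\'ia-Azpeitia, H\'enot, Lessard and Mireles James \cite{CGHLM} gave a computer-assisted proof that a connecting branch of solutions exists. Theorem \ref{P12} proves the conjecture for the global minimizers themselves.

We return to arbitrary $N$ and arbitrary masses, with $d\ge2$. On $V=E_1$ consider the symmetric operator
\[
(A(\rho)\xi)_i=\sum_{j\ne i}m_j\rho_{ij}^{-3}(\xi_i-\xi_j),\qquad \rho_{ji}=\rho_{ij}.
\]
It acts on $E_d$ coordinate by coordinate, and $\nabla U(x)=-A(r(x))x$. We normalize central configurations by $A(r(a))a=\frac29a$, so that $t^{2/3}a$ is a solution for $t>0$. Let $\mu(a)$ be the largest eigenvalue of $A(r(a))$.

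\begin{definition}[Free time minimizers]
A curve is a free time minimizer if each of its compact arcs has the least action among all curves, of any duration, with the same ends. A central configuration $a$ is \emph{minimizing} if $t^{2/3}a$ is a free time minimizer on $[0,\infty)$. It is \emph{minimal} if it minimizes $|x|U(x)$. A solution $x$ is \emph{asymptotic to} $a$ if $t^{-2/3}r(x(t))\to r(a)$ as $t\to\infty$.
\end{definition}

\begin{theorem}\label{free}
\begin{itemize}
\item[(i)] A central configuration $a$ with $\mu(a)\le\frac14$ is minimizing. The converse holds if $a$ lies in a hyperplane.
\item[(ii)] Let $N=3$. A solution is a free time minimizer on some half-line $[t_0,\infty)$ if and only if it is asymptotic to a central configuration $a$ with $\mu(a)\le\frac14$.
\end{itemize}
\end{theorem}

Minimal configurations are minimizing, and the converse question comes from the work of Da Luz and Maderna \cite{DM,Mad}. The answer is negative. For masses $1,m,1$ at $-1,0,1$, the eigenvalues of $A$ are $m+\frac14$, which belongs to the configuration, and $m+2$. After normalization, $\mu\le\frac14$ reads $m+2\le\frac98(m+\frac14)$. So this Euler configuration is minimizing exactly when $m\ge55/4$, whereas only the equilateral triangle is minimal.

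Moeckel, Montgomery and S\'anchez Morgado \cite{MMS} treated the equilateral case of (ii) and excluded the spiralling Euler configurations, those with $\mu>\frac14$. Our contribution to (ii) is the remaining range of masses. The same threshold is known to govern the Morse index \cite{BS,HOY}.

Several ingredients are borrowed. The operator $A$ is the Wintner--Conley matrix \cite{AC}. Convexity bounds with constant coefficients were used for relative equilibria, for instance in \cite{BT}. Proposition \ref{jacobi} is Jacobi's completion of the square. The passage to high dimension in Section 4.3 adapts the low-rank argument of Burer and Monteiro \cite{BM}. The link between scaling and contact dynamics is known \cite{BJS}, and in Section 5 we combine it with the comparison along curves used in \cite{WWY2}.

Section 2 collects the facts that we need. Section 3 proves Proposition \ref{IVP} and some general minimality properties. Theorems \ref{eight} and \ref{P12} are proved in Section 4, and Theorem \ref{free} in Section 5.

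\medskip
\textbf{Notations}.
\begin{itemize}
\item A star denotes the adjoint, and $\R^2$ is identified with $\C$.
\item The \emph{coordinates} of a curve in $E_d=V^d$ are its $d$ components, which are curves in $V$.
\item $C$ and $c$ are positive constants that may change from line to line.
\end{itemize}

\section{Preliminaries and definitions}

\noindent\emph{Configurations as linear maps}.

We identify $x\in E_d$ with the map $\R^d\to V$, $e\mapsto(x_1\cdot e,\dots,x_N\cdot e)$. Then $\langle x,y\rangle=\operatorname{tr}(x^*y)$ and $x^*\dot x=\sum m_ix_i\dot x_i^{\mathsf T}$. The antisymmetric part of $x^*\dot x$ is the angular momentum, which is constant along solutions. For $d=N-1$, the map $x$ is invertible exactly when the bodies do not lie in a hyperplane. Since
\[
|x^*\xi|^2=-\sum_{i<j}m_im_j\xi_i\xi_j\,r_{ij}(x)^2,\qquad\xi\in V,
\]
the equality $r(x)=r(y)$ implies $xx^*=yy^*$.

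\medskip
\noindent\emph{The quadratic form}.

Let
\[
Q_\rho(y,v)=\int\big(\langle\dot y,\dot v\rangle-\langle A(\rho)y,v\rangle\big)dt,\qquad Q_\rho(y)=Q_\rho(y,y).
\]
The value $Q_\rho(y)$ is the sum of the values of $Q_\rho$ on the coordinates of $y$. The difference $\A_\rho(y)-\frac12Q_\rho(y)$ does not depend on $y$. Thus \eqref{fix} says that $x$ minimizes $Q_{r(x)}$ on $\Gamma$. If $x$ has no collisions and $\rho=r(x)$, then
\begin{equation}\label{var}
\begin{split}
\A'(x)v&=Q_\rho(x,v),\\
\A''(x)(v,v)&=Q_\rho(v)+3\int\sum_{i<j}\frac{m_im_j}{\rho_{ij}^5}\big((x_i-x_j)\cdot(v_i-v_j)\big)^2dt .
\end{split}
\end{equation}

\medskip
\noindent\emph{Two known results}.

\begin{proposition}[Existence of the eight \cite{CM}]\label{CM}
For three unit masses there is $q_8\in\Lambda_2^{\rm odd}\cap\Lambda_2^{\rm cyc}$ such that $x^{q_8}$ is a solution. Its restriction to $[0,\tau]$ minimizes $\A$ among the curves in $E_2$ with $x_3(0)=0$ and $r_{12}(x(\tau))=r_{13}(x(\tau))$.
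\end{proposition}

Free time minimizers on a half-line are completely parabolic \cite{DM}. Together with the classical asymptotics of such motions \cite{Ch98}, this gives the following.

\begin{proposition}[Parabolic asymptotics \cite{DM,Ch98}]\label{DM}
Let $d\ge2$. If $x$ is a free time minimizer on $[t_0,\infty)$, then $t^{-2/3}x(t)$ is bounded as $t\to\infty$, and all its limit points are normalized central configurations.
\end{proposition}

\medskip
\noindent\emph{A priori estimates}.

\begin{lemma}\label{apriori}
\begin{itemize}
\item[(i)] For three unit masses, let $x:[0,\tau]\to E_d$ satisfy $r_{13}=r_{23}$ at time $0$ and $r_{12}=r_{13}$ at time $\tau$. If $x$ has a collision, then $\A(x)\ge\frac32(\pi^2\tau)^{1/3}$.
\item[(ii)] If $\phi:[0,\tau]\to\C$ satisfies $\phi(0)\in\R$ and $\phi(\tau)\in e^{i\psi}\R$, where $|\psi|\le\pi/2$, then $\int|\dot\phi|^2\ge(\psi/\tau)^2\int|\phi|^2$.
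\end{itemize}
\end{lemma}

Both estimates are standard; for (i) compare \cite{Ch02}. Their proofs are recalled in the Appendix.

\section{Implicit action functionals}

\subsection{Comparison}

\noindent\emph{Proof of Proposition \ref{IVP}}.
For positive numbers $r$ and $\rho$,
\[
\frac1r-\frac3{2\rho}+\frac{r^2}{2\rho^3}=\frac{(r-\rho)^2(r+2\rho)}{2r\rho^3}.
\]
Hence
\begin{equation}\label{tangent}
U(y)\ge U(y,\rho),\quad\text{with equality if and only if } r(y)=\rho .
\end{equation}
For $y\in\Gamma$ it follows that
\[
\A(y)\ge\A_{r(x)}(y)\ge\A_{r(x)}(x)=\A(x).
\]
If $\A(y)=\A(x)$, both inequalities are equalities. Then $r(y)=r(x)$ almost everywhere, and everywhere by continuity. \hfill$\Box$

\subsection{Minimality and rigidity}

In this subsection, $x:[t_0,t_1]\to E_{N-1}$ is a solution with zero angular momentum, and $x(t)$ is invertible for $t_0<t<t_1$. Put $\rho=r(x)$.

\begin{proposition}[Minimality]\label{jacobi}
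Let $\xi$ be a curve in $V$ with $\xi(t_k)=x(t_k)e_k$, where $e_0,e_1\in\R^{N-1}$. Then
\[
Q_\rho(\xi)\ge e_1\cdot(x^*\dot x)(t_1)e_1-e_0\cdot(x^*\dot x)(t_0)e_0 .
\]
\end{proposition}

\begin{proof}
Choose a smooth $e(t)$ equal to $e_k$ near $t_k$, for $k=0,1$. Then $\xi-xe\in H^1_0$. Since $Q_\rho$ is continuous on $H^1$, we may assume by density that $\xi=xe_k$ near $t_k$.

On $(t_0,t_1)$ put $S=\dot xx^{-1}$. This operator is symmetric, because $x^*Sx=x^*\dot x$ is. By \eqref{newton}, $\dot S+S^2+A(\rho)=0$. Therefore
\[
|\dot\xi|^2-\langle A(\rho)\xi,\xi\rangle=|\dot\xi-S\xi|^2+\frac d{dt}\langle S\xi,\xi\rangle .
\]
Near $t_k$ we have $S\xi=\dot xe_k$. Integration gives the claim.
\end{proof}

\begin{proposition}[Rigidity]\label{rigid}
If a curve $y$ in $E_d$ satisfies $r(y)=\rho$ and $\A(y)\le\A(x)$, then $y$ is the image of $x$ under a fixed linear isometry $\R^{N-1}\to\R^d$.
\end{proposition}

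\begin{proof}
On $(t_0,t_1)$ write $y=xO$, where $O$ is locally $H^1$. From $yy^*=xx^*$ we get $OO^*=I$, so $\dot OO^*$ is antisymmetric. As $\dot x^*x$ is symmetric,
\[
|\dot y|^2=|\dot x|^2+2\operatorname{tr}(\dot x^*x\,\dot OO^*)+|x\dot O|^2=|\dot x|^2+|x\dot O|^2 .
\]
Since $U(y)=U(x)$, the assumption forces $\dot O=0$. The isometry is $O^*$.
\end{proof}

\subsection{From fixed time to free time}

\begin{lemma}\label{tail}
Let $x$ be a solution on $[t_0,\infty)$ with zero energy and bounded velocity. Suppose that each compact arc of $x$ minimizes $\A$ among curves with the same ends and the same duration. Then $x$ is a free time minimizer.
\end{lemma}

\begin{proof}
Let $z$ join $x(t_1)$ to $x(t_2)$ in time $t_2-t_1+\delta$. For large $R$, follow $z$ by the arc $x|_{[t_2,t_2+R]}$, reparametrized linearly so as to last $\kappa R$, where $\kappa=1-\delta/R$. The resulting curve has the ends and the duration of $x|_{[t_1,t_2+R]}$. Since $U(x)=\frac12|\dot x|^2$, minimality gives
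\[
\A(x|_{[t_1,t_2]})\le\A(z)+(\kappa+\kappa^{-1}-2)\int_{t_2}^{t_2+R}\tfrac12|\dot x|^2dt=\A(z)+O(1/R).
\]
Let $R\to\infty$.
\end{proof}

\section{Application I: The figure eight and the family $P_{12}$}

Here $N=3$ and all masses equal $1$.

\subsection{A rearrangement lemma}

We use three spaces of curves $\xi:[0,\tau]\to V$:
\begin{align*}
\X&=\{\xi_3(0)=0,\ \xi_2(\tau)=\xi_3(\tau)\},\\
\Y&=\{\xi_3(0)=0,\ \xi_1(\tau)=0\},\\
\W&=\{\xi_1(0)=\xi_2(0),\ \xi_2(\tau)=\xi_3(\tau)\}.
\end{align*}

\begin{lemma}\label{rearr}
Let $\rho$ be continuous and positive on $[0,\tau]$, and suppose that $Q_\rho\ge0$ on $\X$.
\begin{itemize}
\item[(i)] If $\xi\in\X$, $Q_\rho(\xi)=0$ and $\xi(\tau)=0$, then $\xi=0$.
\item[(ii)] $Q_\rho(\xi)>0$ for every nonzero $\xi\in\W$.
\end{itemize}
\end{lemma}

\begin{proof}
Use the coordinates $f=\xi_1-\frac12(\xi_2+\xi_3)$ and $g=\frac12(\xi_3-\xi_2)$ on $V$. Then
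\[
Q_\rho(\xi)=\int_0^\tau\Big(\frac23\dot f^2+2\dot g^2-\frac{(f+g)^2}{\rho_{12}^3}-\frac{(f-g)^2}{\rho_{13}^3}-\frac{4g^2}{\rho_{23}^3}\Big)dt .
\]
The space $\X$ is given by $f(0)=3g(0)$ and $g(\tau)=0$. The space $\W$ is given by $f(0)=-g(0)$ and $g(\tau)=0$. For $\xi$ in either space, define $\tilde\xi\in\X$ by
\[
\tilde g(t)=\int_t^\tau|\dot g|,\qquad\tilde f(t)=3\tilde g(0)+\int_0^t|\dot f| .
\]
The kinetic terms of $\xi$ and $\tilde\xi$ agree. We have $|g|\le\tilde g$ and $|f|\le\tilde f$, so $|f+g|\le\tilde f+\tilde g$. In both spaces $|f(0)-g(0)|=2|g(0)|$, and so
\[
|f-g|(t)\le2\tilde g(0)+\int_0^t\big(|\dot f|+|\dot g|\big)=(\tilde f-\tilde g)(t).
\]
Thus $Q_\rho(\xi)\ge Q_\rho(\tilde\xi)\ge0$. If $Q_\rho(\xi)=0$, then $Q_\rho(\tilde\xi)=0$ and
\begin{equation}\label{equal}
|f+g|=\tilde f+\tilde g\quad\text{on }[0,\tau].
\end{equation}

(i) At $t=\tau$, \eqref{equal} gives $\tilde f(\tau)=0$. Hence $\dot f=\dot g=0$, and $\xi=0$.

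(ii) Let $\xi\in\W$ and $Q_\rho(\xi)=0$. At $t=0$, \eqref{equal} gives $\tilde g(0)=0$, so $g=\tilde g=0$. A zero of a nonnegative form is orthogonal, for that form, to the whole space. Pairing $\tilde\xi$ with the element of $\X$ whose coordinates are $(3,1-t/\tau)$, we get
\[
\int_0^\tau\tilde f\,\Big(\frac{4-t/\tau}{\rho_{12}^3}+\frac{2+t/\tau}{\rho_{13}^3}\Big)dt=0 .
\]
Therefore $\tilde f=0$, and $\xi=0$.
\end{proof}

\subsection{Proof of Theorem \ref{eight}}

The Lagrangian of a choreography has period $T/3$. It is even for $q\in\Lambda_d^{\rm odd}$, and it also has period $T/2$ for $q\in\Lambda_d^{\rm cyc}$. In both cases the action of $q$ is six times the action of $x^q$ on $[0,2\tau]$.

\medskip
\noindent\textbf{Step 1}. \emph{Let $q\in\Lambda_2^{\rm odd}$ be such that $x=x^q$ is a solution which is never collinear on $(0,2\tau)$. Then the minimizers on $\Lambda_d^{\rm odd}$ are the isometric images of $q$.}

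Every odd $T$-periodic function vanishes at $0$ and $T/2$, and its derivative is even. Hence
\begin{align*}
x_3&=0,& x_1&=-x_2,&\dot x_1&=\dot x_2&&\text{at }t=0,\\
x_2&=0,& x_1&=-x_3,&\dot x_1&=\dot x_3&&\text{at }t=2\tau .
\end{align*}
So $x^*\dot x=0$ at both ends, and in particular the angular momentum is zero. The ranges of $x(0)$ and $x(2\tau)$ are the lines $\{\xi_3=0\}$ and $\{\xi_2=0\}$ of $V$. Let $\widehat Q$ be the form $Q_{r(x)}$ on $[0,2\tau]$. Integration by parts and Proposition \ref{jacobi} give
\begin{equation}\label{pos}
\widehat Q(x)=0,\qquad\widehat Q(\xi)\ge0\quad\text{whenever }\xi_3(0)=\xi_2(2\tau)=0 .
\end{equation}

For $q'\in\Lambda_d^{\rm odd}$, every coordinate of $x^{q'}$ satisfies these end conditions. Thus \eqref{fix} holds on the set of restrictions $x^{q'}|_{[0,2\tau]}$. Each restriction determines $q'$, so Propositions \ref{IVP} and \ref{rigid} prove the assertion.

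\medskip
\noindent\textbf{Step 2}. \emph{The solution $x=x^{q_8}$ is never collinear on $(0,2\tau)$.}

The two symmetries of $q_8$ give
\begin{equation}\label{sym}
(x_1,x_2,x_3)(2\tau-t)=(\bar x_1,\bar x_3,\bar x_2)(t).
\end{equation}
So it is enough to exclude that $x(t_*)$ lies on a line $\ell$ for some $t_*\in(0,\tau]$. We show that the velocities at $t_*$ would be parallel to $\ell$.

If $t_*<\tau$, reflect $x|_{[0,t_*]}$ in $\ell$. This produces another collision-free minimizer of the problem in Proposition \ref{CM}. It is therefore smooth at $t_*$, which gives the claim.

If $t_*=\tau$, then \eqref{sym} forces $x(\tau)=(0,ib,-ib)$ with $b$ real and nonzero. Differentiating \eqref{sym} gives $\re\dot x_1=0$ and $\re\dot x_3=-\re\dot x_2$ at $\tau$. The angular momentum equals $-2b\re\dot x_2(\tau)$, and it vanishes as in Step 1. The claim follows again.

The motion would thus stay on $\ell$, and the bodies would keep their order. But body $3$ is in the middle at time $0$, and body $2$ at time $2\tau$. This contradiction completes Step 2. Parts (i) and (iii) follow from Steps 1 and 2.

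\medskip
\noindent\textbf{Step 3}. \emph{Proof of (ii).}

Let $x=x^{q_8}$ and $\rho=r(x)$. Write $Q_\rho$ for the form on $[0,\tau]$ and $\widehat Q$ for the form on $[0,2\tau]$. By \eqref{sym}, the involution
\[
(P\xi)(t)=(\xi_1,\xi_3,\xi_2)(2\tau-t)
\]
preserves $\widehat Q$, and $\widehat Q(\xi)=2Q_\rho(\xi|_{[0,\tau]})$ when $P\xi=\pm\xi$. Elements of $\X$ extend to $[0,2\tau]$ with $P\xi=\xi$, and elements of $\Y$ with $P\xi=-\xi$. The extensions satisfy the end conditions in \eqref{pos}. Hence $Q_\rho\ge0$ on $\X$ and $\Y$. By Lemma \ref{rearr},
\begin{equation}\label{three}
Q_\rho\ge0\quad\text{on }\X,\ \Y\text{ and }\W .
\end{equation}

Let $q\in\Lambda_d^{\rm cyc}$. Its first coordinate changes sign after half a period. After a time shift, this coordinate vanishes at $0$ and $T/2$. Then \eqref{pos} applies to the first coordinate of $x^q$.

The other coordinates of $q$ have period $T/2$. If $\xi$ is a corresponding coordinate of $x^q$, then $\xi_j(2\tau)=\xi_{j+1}(0)$, with indices modulo $3$. So $(P\xi)(0)=(\xi_2,\xi_1,\xi_3)(0)$. The curves $\xi^\pm=\frac12(\xi\pm P\xi)$ therefore restrict to elements of $\W$ and $\Y$ respectively. They are orthogonal for $\widehat Q$, so \eqref{three} gives
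\[
\widehat Q(\xi)=\widehat Q(\xi^+)+\widehat Q(\xi^-)\ge0 .
\]

Thus $\widehat Q(x^q)\ge0=\widehat Q(x)$, and $q_8$ is a minimizer by Proposition \ref{IVP}. If the shifted loop $q$ is also a minimizer, Propositions \ref{IVP} and \ref{rigid} show that $x^q$ is an isometric image of $x$ on $[0,2\tau]$. By symmetry $x^q$ has no collisions. Any variation supported in an interval shorter than $2\tau$ extends to a variation within $\Lambda_d^{\rm cyc}$, so $x^q$ solves \eqref{newton} on $\R$. Hence it is the same isometric image of $x$ at all times. \hfill$\Box$

\subsection{Proof of Theorem \ref{P12}}

We have $\Gamma_\theta=\HH_\theta\times\X$, where $\HH_\theta$ is the real vector space of horizontal parts $\eta$. Write $\eta_j=\eta_+\omega^j+\eta_-\omega^{-j}$ with $\omega=e^{2\pi i/3}$. This decomposition is orthogonal, and $\HH_\theta$ is given by
\begin{equation}\label{lines}
\eta_\pm(0)\in\R,\qquad\eta_\pm(\tau)\in e^{i(\theta\pm\pi/3)}\R .
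\end{equation}
The end conditions of $\X$ are two lines of $V$ at angle $\pi/6$. By Lemma \ref{apriori}(ii),
\begin{equation}\label{poinc}
\int_0^\tau|\dot x|^2\ge\Big(\frac\pi{6\tau}\Big)^2\int_0^\tau|x|^2,\qquad x\in\Gamma_\theta,\quad0\le\theta\le\frac\pi6 .
\end{equation}

Put $\psi=\pi/3-\theta$. By \eqref{lines}, $\Gamma_\theta$ contains the horizontal equilateral triangle that turns uniformly through the angle $\psi$, with side $l$ given by $3l^{-3}=(\psi/\tau)^2$. This is Lagrange's solution. Along it $A=(\psi/\tau)^2I$, and its action is $\frac32(9\psi^2\tau)^{1/3}$.

\medskip
\noindent\textbf{Step 1}. \emph{Suppose that $Q_\rho\ge0$ on $\Gamma_\theta$. Then the real linear functionals
\[
\alpha(\eta)=\im\big(e^{-i\theta}(\eta_2-\eta_3)(\tau)\big),\qquad\beta(\xi)=\xi_1(\tau)
\]
are injective on the null spaces of $Q_\rho$ in $\HH_\theta$ and in $\X$, respectively.}

For $\beta$ this is Lemma \ref{rearr}(i). Let $\eta\in\HH_\theta$ satisfy $Q_\rho(\eta)=0$ and $\alpha(\eta)=0$. Since $(\eta_2-\eta_3)(\tau)\in ie^{i\theta}\R$, we get $\eta_2(\tau)=\eta_3(\tau)$. All three points $\eta_j(\tau)$ then lie on $e^{i\theta}\R$. Moreover $\re\eta\in\W$ and $\im\eta\in\X$. Lemma \ref{rearr}(ii) gives $\re\eta=0$ and $Q_\rho(\im\eta)=0$. As $\cos\theta\ne0$, it follows that $\eta(\tau)=0$. Lemma \ref{rearr}(i) now gives $\eta=0$.

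\medskip
\noindent\textbf{Step 2}. \emph{There is a collision-free $x\in\Gamma_\theta$ such that $Q_{r(x)}\ge0$ on $\Gamma_\theta$ and $Q_{r(x)}(x)=0$.}

For $\theta=0$ we have $\HH_0=\W+i\Y$. By \eqref{pos}, \eqref{sym} and \eqref{three}, we may take $x=(i\im x^{q_8},\re x^{q_8})$. For $\theta=\pi/6$, \eqref{poinc} shows that we may take Lagrange's solution.

Let $0<\theta<\pi/6$. Consider curves in $E_{27}$ made of nine blocks $(\eta^k,\xi^k)\in\Gamma_\theta$, $k=1,\dots,9$. By \eqref{poinc} and weak lower semicontinuity, $\A$ has a minimizer $X$ among them. Taking Lagrange's solution in one block and zero in the others shows that
\[
\A(X)\le\tfrac32(9\psi^2\tau)^{1/3}<\tfrac32(\pi^2\tau)^{1/3}.
\]
Each block satisfies the end conditions of Lemma \ref{apriori}(i), and so does $X$. Hence $X$ has no collisions. Put $\rho=r(X)$.

By \eqref{var}, $Q_\rho(\eta^k)=Q_\rho(\xi^k)=0$, and each block solves the linear equation $\ddot v=-A(\rho)v$. The solutions of this equation form a real space of dimension $8$ in $E_2$, and of dimension $4$ in $E_1$. So there are unit vectors $b,b'\in\R^9$ with
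\[
\sum_kb_k\eta^k=0,\qquad\sum_kb'_k\xi^k=0 .
\]
Given $(\eta,\xi)\in\Gamma_\theta$, let $v$ be the variation with blocks $(b_k\eta,b'_k\xi)$. Then $(X_i-X_j)\cdot(v_i-v_j)=0$ for all $i,j$. By \eqref{var},
\[
0\le\A''(X)(v,v)=Q_\rho(\eta)+Q_\rho(\xi).
\]

Thus $Q_\rho\ge0$ on $\Gamma_\theta$. By Step 1, both null spaces have dimension at most one. We can therefore write $\eta^k=n_k\eta^*$ and $\xi^k=n'_k\xi^*$, with $\eta^*,\xi^*$ in the null spaces and $n,n'$ unit vectors of $\R^9$. The curve $x=(\eta^*,\xi^*)\in\Gamma_\theta$ has $r(x)=\rho$ and $Q_\rho(x)=0$, as required.

\medskip
\noindent\textbf{Step 3}. \emph{Uniqueness and continuity.}

The curve $x$ of Step 2 satisfies \eqref{fix}. By Proposition \ref{IVP} it is a minimizer, hence a solution. Every minimizer $(\eta,\xi)$ has mutual distances $\rho=r(x)$ and satisfies $Q_\rho(\eta)=Q_\rho(\xi)=0$. Now $|\alpha(\eta)|=\rho_{23}(\tau)$, so Step 1 determines $\eta$ up to sign. The identity
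\[
\tfrac94\beta(\xi)^2=\rho_{12}(\tau)^2-|(\eta_1-\eta_2)(\tau)|^2
\]
then determines $\xi$ up to sign. Changes of sign preserve the action. Let $x^\theta$ be the only minimizer with $\alpha\ge0$ and $\beta\ge0$.

Let $\theta_k\to\theta$. Multiplying $\eta^\theta$ by $e^{i(\theta_k-\theta)t/\tau}$ turns $x^\theta$ into a curve in $\Gamma_{\theta_k}$ whose action tends to $\A(x^\theta)$. So $\limsup\A(x^{\theta_k})\le\A(x^\theta)$. By \eqref{poinc}, the sequence $x^{\theta_k}$ is bounded in $H^1$, and hence relatively compact in the uniform norm. Each limit point belongs to $\Gamma_\theta$, is a minimizer by lower semicontinuity, and has $\alpha\ge0$ and $\beta\ge0$. It therefore equals $x^\theta$. The two ends of the path were identified in Step 2. \hfill$\Box$

\section{Application II: Free time minimizers}

\subsection{The contact Hamiltonian system in self-similar variables}

For $t>0$ put $s=\log t$ and $y=t^{-2/3}x$, and let a prime denote $d/ds$. Consider the contact Lagrangian and its Hamiltonian
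\begin{align*}
L(y,u,y')&=\tfrac12|y'+\tfrac23y|^2+U(y)-\tfrac13u,\\
H(y,u,p)&=\tfrac12|p|^2-\tfrac23\langle p,y\rangle-U(y)+\tfrac13u .
\end{align*}
If $u'=L(y,u,y')$, then the action of an arc of $x$ equals the increment of $e^{s/3}u$. When $x$ is a solution and $p=t^{1/3}\dot x$, the triple $(y,u,p)$ solves the contact Hamilton equations
\begin{equation}\label{contact}
y'=p-\tfrac23y,\qquad p'=\tfrac13p+\nabla U(y),\qquad u'=\langle p,y'\rangle-H(y,u,p).
\end{equation}

The compactness and smoothness assumptions of \cite{WWY2} fail here, so we define the implicit action function directly, in Herglotz's form. Let $h_{y_0,u_0}(z,s)$ be the infimum of $v(s)$ over curves $\gamma:[0,s]\to E_d$ of finite action from $y_0$ to $z$, where $v'=L(\gamma,v,\gamma')$ and $v(0)=u_0$.

\begin{proposition}\label{contactmin}
Let $x$ be a solution on $[e^{s_0},\infty)$, where $s_0>0$. Suppose that
\begin{equation}\label{hardy}
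A(r(y(s)))\le\Big(\frac14+\frac1{4s^2}\Big)I,\qquad s\ge s_0 .
\end{equation}
Then $h_{y(s_1),u(s_1)}(y(s_2),s_2-s_1)=u(s_2)$ whenever $s_0\le s_1<s_2$. Equivalently, every compact arc of $x$ minimizes $\A$ for its ends and its duration.
\end{proposition}

\begin{proof}
For $z\in E_d$ write $e=z-y(s)$, and define
\[
w(z,s)=u(s)+\langle p(s),e\rangle+\tfrac12k(s)|e|^2,\qquad k(s)=\frac12+\frac1{2s}.
\]
Let $A=A(r(y(s)))$. By \eqref{tangent},
\[
U(z)\ge U(z,r(y))=U(y)+\langle\nabla U(y),e\rangle-\tfrac12\langle Ae,e\rangle .
\]
Insert this bound in $w_s+H(z,w,w_z)$. The terms of order $0$ and $1$ in $e$ cancel by \eqref{contact}, and we obtain
\[
w_s+H(z,w,w_z)\le\tfrac12(k'+k^2-k)|e|^2+\tfrac12\langle Ae,e\rangle .
\]
Since $k'+k^2-k=-\frac14-\frac1{4s^2}$, the right side is nonpositive.

Let $\gamma$ be a curve of finite action on $[s_1,s_2]$ with the same ends as $y$. Let $v'=L(\gamma,v,\gamma')$ with $v(s_1)=u(s_1)$, and set $F(s)=v(s)-w(\gamma(s),s)$. Fenchel's inequality gives, almost everywhere,
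\[
F'\ge L(\gamma,v,\gamma')-L(\gamma,w,\gamma')=-\tfrac13F .
\]
As $F(s_1)=0$, we conclude that $v(s_2)\ge w(y(s_2),s_2)=u(s_2)$. Equality holds for $\gamma=y$.
\end{proof}

\subsection{Proof of Theorem \ref{free}}

We need two lemmas on a solution $x$ that is asymptotic to a central configuration $a$. By \eqref{contact},
\begin{equation}\label{damped}
y''+\tfrac13y'=\nabla\Phi(y),\qquad\Phi(y)=U(y)+\tfrac19|y|^2 .
\end{equation}
The curve $y$ approaches the compact manifold $\Sigma$ of isometric images of $a$, on which $\nabla\Phi=0$. So the right side of \eqref{damped} tends to $0$, and hence $y'\to0$. It follows that $\dot x\to0$ and that $x$ has zero energy.

The first lemma is the second variation argument of \cite{BS,MMS}.

\begin{lemma}\label{spiral}
If $a$ lies in a hyperplane and $\mu(a)>\frac14$, then $x$ is not a free time minimizer on any half-line $[t_0,\infty)$.
\end{lemma}

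\begin{proof}
Suppose that it is. Choose $\lambda_n\to\infty$ with $y(\log\lambda_n)\to b\in\Sigma$. Since $y'\to0$, the rescaled minimizers $\lambda_n^{-2/3}x(\lambda_nt)$ converge to $t^{2/3}b$, locally uniformly on $(0,\infty)$. By \eqref{var}, the second variation at $t^{2/3}b$ is nonnegative on variations with compact support in $(0,\infty)$.

Let $\xi\in V$ be a unit eigenvector for $\mu(a)$, and let $e\in\R^d$ be a unit vector orthogonal to all the $b_i$. Take $v_i=f(t)\xi_ie$, where $f(t)=\sqrt t\sin(\nu\log t)$ on $[1,\exp(\pi/\nu)]$ and $f=0$ elsewhere. The second variation equals
\[
\int\Big(\dot f^2-\mu(a)\frac{f^2}{t^2}\Big)dt=\Big(\frac14+\nu^2-\mu(a)\Big)\int\frac{f^2}{t^2}\,dt .
\]
This is negative for small $\nu>0$, a contradiction.
\end{proof}

\begin{lemma}\label{rate}
If $N=3$ and $\mu(a)\le\frac14$, then \eqref{hardy} holds for some $s_0>0$.
\end{lemma}

\begin{proof}
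This is clear if $\mu(a)<\frac14$. Let $\mu(a)=\frac14$. The coordinates of a noncollinear configuration span $V$, which would give $A(r(a))=\frac29I$. So $a$ is collinear, and $A=A(r(a))$ has the eigenvalues $\frac29$ and $\frac14$.

The Hessian of $\Phi$ at $a$ is $\frac29I+2A$ on displacements along the line of $a$. It is $\frac29I-A$ in each perpendicular direction. Its kernel is therefore exactly the tangent space of $\Sigma$. Near $\Sigma$ this gives
\[
|\Phi(y)-\Phi(a)|\le C\operatorname{dist}(y,\Sigma)^2\le C|\nabla\Phi(y)|^2 .
\]
Following \cite{HJ}, put
\[
D=|y'|^2+|\nabla\Phi(y)|^2,\qquad G=\tfrac12|y'|^2+\Phi(a)-\Phi(y)-\varepsilon\langle\nabla\Phi(y),y'\rangle .
\]
For small fixed $\varepsilon>0$ and all large $s$, we have $G\le CD$ and
\[
G'=-\tfrac13|y'|^2-\varepsilon|\nabla\Phi|^2-\varepsilon\langle\nabla^2\Phi\,y',y'\rangle+\tfrac\varepsilon3\langle\nabla\Phi,y'\rangle\le-\tfrac\varepsilon2D .
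\]
Since $G\to0$, it follows that $0\le G\le Ce^{-cs}$ and $\int_s^\infty|y'|^2\le Ce^{-cs}$. The Cauchy--Schwarz inequality on unit intervals then shows that $y$ converges exponentially fast to a point of $\Sigma$. Thus $A(r(y(s)))\le(\frac14+Ce^{-cs})I$, which implies \eqref{hardy} for large $s$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{free}}.
(i) Let $\mu(a)\le\frac14$ and $x(t)=t^{2/3}a$, so that $y\equiv a$. By Proposition \ref{contactmin} and Lemma \ref{tail}, $x$ is a free time minimizer on $[2,\infty)$. By scaling, it is one on $[\varepsilon,\infty)$ for every $\varepsilon>0$.

Let $z$ join $0$ to $x(t_1)$. Preceding $z$ by the reversed arc $x|_{[0,\varepsilon]}$ gives
\[
\A(z)+\A(x|_{[0,\varepsilon]})\ge\A(x|_{[\varepsilon,t_1]}).
\]
Letting $\varepsilon\to0$ shows that $a$ is minimizing. The converse follows from Lemma \ref{spiral}.

(ii) Sufficiency follows from Lemma \ref{rate}, Proposition \ref{contactmin} and Lemma \ref{tail}.

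Conversely, let $x$ be a free time minimizer on $[t_0,\infty)$. By the theorems of Euler and Lagrange, there are four normalized central configurations up to isometry. The limit set in Proposition \ref{DM} is connected, so $x$ is asymptotic to one of them, say $a$. If $a$ is equilateral, then $\mu(a)=\frac29$. If $a$ is collinear, it lies in a hyperplane, and Lemma \ref{spiral} gives $\mu(a)\le\frac14$. \hfill$\Box$

\section{Appendix: Proof of Lemma \ref{apriori}}

(i) Gordon's inequality \cite{Gor} states that, for $m>0$,
\[
\int_0^l\Big(\frac m2\dot R^2+\frac1R\Big)dt\ge\frac32(4\pi^2ml)^{1/3}
\]
for every nonnegative $R\in H^1([0,l])$ that vanishes at both ends. By reflection, the bound $\frac32(\pi^2ml)^{1/3}$ holds if $R$ vanishes at one end.

Join the functions $r_{12}(x(t))$, $r_{13}(x(\tau-t))$ and $r_{23}(x(t))$, $0\le t\le\tau$, in this order. By the end conditions, the result is an $H^1$ function $R$ on $[0,3\tau]$. It vanishes at some point $l$. Since $|\dot x|^2=\frac13\sum_{i<j}|\dot x_i-\dot x_j|^2$,
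\[
\A(x)\ge\int_0^{3\tau}\Big(\frac16\dot R^2+\frac1R\Big)dt\ge\frac32\Big(\frac{\pi^2}3\Big)^{1/3}\big(l^{1/3}+(3\tau-l)^{1/3}\big)\ge\frac32(\pi^2\tau)^{1/3}.
\]

(ii) Extend $\phi$ by $\phi(-t)=\overline{\phi(t)}$. Then $e^{-i\psi t/\tau}\phi(t)$ takes the same value at $\pm\tau$. Its Fourier series expands $\phi$ in the orthogonal functions $e^{i(\psi+n\pi)t/\tau}$, $n\in\mathbf Z$. Since $|\psi+n\pi|\ge|\psi|$, Parseval's identity gives the inequality. \hfill$\Box$

\end{document}
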